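\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathbb D}
\newcommand{\CH}{\mathbb H^p_{\C}}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\Upo}{\mathrm U(p,1)}
\newcommand{\PUpo}{\mathrm{PU}(p,1)}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Critical Exponents of Flat U$(p,1)$ Structures]
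{The Critical Exponents of Flat U$(p,1)$ Structures on Riemann Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14H60, 22E40, 53C43}
\keywords{Toledo invariant, Higgs bundles, Hausdorff dimension}

\begin{abstract}
The components of the moduli space of flat $\Upo$-connections on a compact
Riemann surface of genus $g>1$ are indexed by the Toledo invariant $\tau$.
Put $s=|\tau|/(2g-2)$. We show that, when $\tau\ne0$, any discrete group
containing the holonomy has critical exponent at least $(1-3s/4)^{-1/2}$.
For the Hodge bundles of largest area, we find the optimal bound
independent of $p$, which is $(1-s/2)^{-1}$. As $p\to\infty$, the infimum
of the Hausdorff dimension of limit sets on each component is thereby
determined up to a factor of at most $\sqrt{9/8}$.
\end{abstract}
\maketitle

\section{Introduction and Results}

Let $X$ be a compact Riemann surface of genus $g>1$, and let
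$$
\M=\Hom^+(\pi_1(X),\Upo)/\Upo
$$
be the moduli space of semi-simple representations. Xia proved that the
connected components of $\M$ are the level sets $\M_\tau$ of the Toledo
invariant, an even integer with $|\tau|\le 2g-2$ \cite{Xi}. This paper
concerns what the component of a representation says about its geometry.
Throughout,
$$
s=\frac{|\tau|}{2g-2}\in[0,1].
$$

The group $\Upo$ acts through $\PUpo$ on complex hyperbolic space $\CH$,
normalized to have holomorphic sectional curvature $-4$. The critical
exponent $\delta(\Gamma)$ of a discrete group $\Gamma\subset\PUpo$ is the
abscissa of convergence of $\sum_\gamma e^{-a\dist(o,\gamma o)}$. Call a
representation $\rho$ convex cocompact if its orbit maps are
quasi-isometric embeddings. It then acts discretely and faithfully. Its
limit set is a topological circle, whose Hausdorff dimension in the
Carnot--Carath\'eodory metric is the critical exponent $\delta(\rho)$ of
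the image \cite{Co2}. For $p\ge2$, Goldman, Kapovich and Leeb found convex
cocompact representations in every $\M_\tau$ \cite{GKL}.

Two classical theorems govern the ends of the range. By Bowen's theorem, as
extended by Bourdon, a convex cocompact $\rho$ has $\delta(\rho)\ge1$, with
equality only if it preserves a real hyperbolic plane \cite{Bow,Bou}. In
that case $s=0$. By Toledo's theorem, a representation with $s=1$ acts
properly and cocompactly on a complex line, so $\delta(\rho)=2$ \cite{To}.
We know of no earlier bound depending on $\tau$ for the components in
between. The first result gives one. It applies to all
$\PUpo$-representations, faithful or not.

\begin{thm}\label{thm:main}
Let $\Gamma\subset\PUpo$ be discrete and let $\rho:\pi_1(X)\to\Gamma$ be a
homomorphism with Toledo invariant $\tau$. If $\tau\neq0$, or if $\rho$ is
faithful, then
\begin{equation}\label{eq:main}
\delta(\Gamma)\ \ge\ \Big(1-\frac{3s}4\Big)^{-1/2}.
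\end{equation}
When $\rho$ is convex cocompact with image $\Gamma$, equality holds if and
only if $\Gamma$ preserves a real hyperbolic plane or a complex line.
\end{thm}

Written as
$$
|\tau|\le\frac43\Big(1-\frac1{\delta(\Gamma)^2}\Big)(2g-2),
$$
the inequality improves the Milnor--Wood bound whenever $\delta(\Gamma)<2$.

The second result shows that \eqref{eq:main} is close to optimal on every
component. Xia's proof deforms each Higgs bundle down to a binary Hodge
bundle. We use instead the ternary Hodge bundles of largest area, which we
call extremal (Definition~\ref{def:ext}). Complex conjugation changes the
sign of $\tau$, so it suffices to treat $\tau>0$.

\begin{thm}\label{thm:hodge}
Let $\tau$ be even with $0<\tau<2g-2$.
\begin{enumerate}
\item For each $p\ge2$, $\M_\tau$ contains extremal Hodge bundles. The
holonomy $\rho$ of any one of them is convex cocompact and satisfies
$$
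\Big(1-\frac s2\Big)^{-1}\le\delta(\rho)<2 .
$$
\item The lower bound is optimal. For each $\eps>0$ and all large $p$,
some extremal Hodge bundle in $\M_\tau$ has
$\delta(\rho)<(1-s/2)^{-1}+\eps$.
\end{enumerate}
\end{thm}

In (2) the Riemann surface $X$ is arbitrary and stays fixed. Let
$\delta_p(\tau)$ be the infimum of $\delta(\rho)$ over the convex cocompact
representations in $\M_\tau$. It is non-increasing in $p$.

\begin{cor}\label{cor:main}
For every $g>1$ and every even $\tau$ with $|\tau|\le2g-2$,
$$
\Big(1-\frac{3s}4\Big)^{-1/2}\le\ \lim_{p\to\infty}\delta_p(\tau)\ \le
\Big(1-\frac s2\Big)^{-1}.
$$
The two bounds agree at $s=0$ and $s=1$, and their ratio never exceeds
$\sqrt{9/8}<1.061$.
\end{cor}

The proof of Theorem~\ref{thm:main} compares two bounds on area. Sanders
used this strategy, with Katok's entropy inequality \cite{Ka}, for
quasi-Fuchsian groups \cite{Sa}. For minimal immersions with $p=2$ that are
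neither holomorphic nor anti-holomorphic, our upper bound on area follows
from the work of Loftin and McIntosh \cite[Proposition 3.5]{LM}. Our lower
bound uses the smoothing technique of Gromov \cite{Gr} and of Besson,
Courtois and Gallot \cite{BCG}. The isoperimetric inequality enters as in
Thurston's harmonic measure proof of the Milnor--Wood inequality.

In Theorem~\ref{thm:hodge}, convex cocompactness comes from a gradient
argument of Filip \cite{Fi}, used by Li and Zhang \cite{LZ} for closely
related Higgs bundles. The new assertions are those about $\delta$. The
lower bound is akin to the comparison of Lyapunov exponents with degrees in
\cite{EKMZ,Fi}. The bundles in (2) approximate one of the actions of
$\mathrm{PU}(1,1)$ on infinite-dimensional complex hyperbolic space
classified in \cite{Ru}. Song obtained homogeneous limits of a similar kind
for harmonic maps into spheres \cite{So}.

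\subsection{The optimal bound for all representations}
We conjecture that \eqref{eq:main} holds with $(1-s/2)^{-1}$ on the right,
so that the upper bound in Corollary~\ref{cor:main} is the exact value. We
have not been able to prove this. The flat bundle of an extremal Hodge
bundle has a positive holomorphic line sub-bundle, and our proof of the
optimal bound depends on it. A general representation offers no evident
substitute.

\section{Background and Preliminaries}

Write $X=\D/\pi_1(X)$, where the unit disc $\D$ has the metric
$|dz|^2/(1-|z|^2)^2$ of curvature $-4$ and distance function $r$. Then $X$
has area $\pi(g-1)$, and $\pi_1(X)$ has critical exponent $2$ on $\D$. Put
$\Delta=(1-|z|^2)^2\partial_z\partial_{\bar z}$. The curvature of a
Hermitian holomorphic bundle $(V,h)$ is the endomorphism
$$
K(V)=K(h)=-(1-|z|^2)^2\,\partial_{\bar z}(h^{-1}\partial_zh).
$$
Thus $\pi\deg V=\int_X\tr K(V)$, and the canonical bundle $\Omega$ has
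curvature $2$. Forms are evaluated on $(1-|z|^2)\partial_z$ or its
conjugate. Endomorphisms always carry the Hilbert--Schmidt norm.

The points of $\CH$ are the negative lines in $\C^{p,1}$, and
$\cosh\dist(x,y)=|\la x,y\ra|$ for representatives with
$\la x,x\ra=\la y,y\ra=-1$. Let $\omega$ be the K\"ahler form. With the
sign convention of \cite{Xi},
$$
\tau(\rho)=-\frac2\pi\int_Xf^*\omega
$$
for any smooth $\rho$-equivariant map $f:\D\to\CH$. If $\rho$ fixes a point
at infinity, a Busemann function provides an invariant primitive of
$\omega$, and $\tau(\rho)=0$.

\subsection{The $\Upo$-Higgs bundles}
A $\Upo$-Higgs bundle is a holomorphic bundle $V=V_P\oplus V_Q$ of degree
$0$, with summands of ranks $p$ and $1$, together with a Higgs field $\Phi$
made of holomorphic maps
$$
\Phi_1:V_P\to V_Q\otimes\Omega,\qquad \Phi_2:V_Q\to V_P\otimes\Omega .
$$
A metric $h$ making the summands orthogonal is harmonic if
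$$
\E(h):=K(h)+[\Phi,\Phi^*]=0 .
$$
Put $u=|\Phi_1|^2$, $v=|\Phi_2|^2$ and $q=\Phi_1\Phi_2$. The equation reads
\begin{equation}\label{eq:hitchin}
K(V_Q)=v-u,\qquad K(V_P)=\Phi_1^*\Phi_1-\Phi_2\Phi_2^* .
\end{equation}
The connection $\nabla_h+\Phi+\Phi^*$ is then flat and preserves the form
$h|_{V_P}\oplus(-h|_{V_Q})$. The line $V_Q$ defines an equivariant harmonic
map $f:\D\to\CH$, whose pull-back metric has eigenvalues $u+v\pm2|q|$. With
$d=-\deg V_Q$, the energy, area and Toledo invariant are
\begin{equation}\label{eq:EA}
\begin{gathered}
E(f)=\int_X(u+v),\qquad \Area(f)=\int_X\sqrt{(u+v)^2-4|q|^2},\\
\tau=2d=\frac2\pi\int_X(u-v).
\end{gathered}
\end{equation}

Conversely, a $\PUpo$-representation with no fixed point at infinity has an
equivariant harmonic map, and this map minimizes energy \cite{Co1}. Locally
it arises from the construction above. Even if the representation does not
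lift to $\Upo$, the bundle $\Hom(V_P,V_Q)$ and the fields $\Phi_1,\Phi_2$
are defined on $X$, and the integral formulas in \eqref{eq:EA} hold.

A ternary Hodge bundle is a Higgs bundle with $V_P=V_1\oplus V_2$ whose
Higgs field consists of maps $\Phi_1:V_2\to V_Q\otimes\Omega$ and
$\Phi_2:V_Q\to V_1\otimes\Omega$. A metric, sub-bundle or endomorphism is
called graded if it respects the decomposition $V_2\oplus V_Q\oplus V_1$.

\begin{thm}[Simpson \cite{Si}]\label{thm:simpson}
If every proper non-zero graded $\Phi$-invariant sub-bundle of a ternary
Hodge bundle has negative degree, then the bundle has a graded harmonic
metric.
\end{thm}

\begin{defin}\label{def:ext}
An extremal Hodge bundle is a ternary Hodge bundle with a graded harmonic
metric for which $\Phi_1:V_2\to V_Q\otimes\Omega$ is an isomorphism.
\end{defin}

\subsection{The Gromov norm}
We need the following facts about the $\ell^1$ semi-norm on
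$H_2(\Gamma;\R)$.

\begin{thm}\label{thm:gromov}
Let $\alpha\in H_2(\Gamma;\R)$ be the image of an integral class.
\begin{enumerate}
\item $\|\alpha\|$ is the supremum of $\la c,\alpha\ra$ over the invariant
alternating cocycles $c:\Gamma^3\to[-1,1]$.
\item $\|\alpha\|$ is the infimum of $(4g'-4)/n$ over the integers $n\ge1$,
closed oriented surfaces $X'$ of genus $g'>1$, and homomorphisms
$\pi_1(X')\to\Gamma$ taking $[X']$ to $n\alpha$.
\item The fundamental class of $\pi_1(X)$ has norm $4g-4$.
\end{enumerate}
\end{thm}
\begin{proof}
See \cite{Gr,BG}.
\end{proof}

\section{The Area of Equivariant Surfaces}

Let $A(\rho)$ be the infimum of $\Area(f)$ over all smooth
$\rho$-equivariant maps.

\begin{prop}\label{prop:upper}
If $\rho$ has no fixed point at infinity, then
$$
A(\rho)\le4\pi(g-1)-\frac{3\pi}2|\tau| .
$$
\end{prop}
\begin{proof}
Given an equivariant map, add a small multiple of a fixed metric to its
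pull-back metric. In the resulting conformal structure, the energy of the
map is at most the area of the new metric. Hence there are complex
structures on $X$ and harmonic maps $f_n$ with $E(f_n)\to A(\rho)$. Since
$A(\rho)\le\Area(f_n)\le E(f_n)$, we also have $E(f_n)-\Area(f_n)\to0$.

Let $f$ be one of these maps. We may assume it is not constant, since
otherwise $A(\rho)=\tau=0$. By \eqref{eq:hitchin}, the curvatures of the
bundles in which $\Phi_1,\Phi_2$ take values satisfy
\begin{align*}
\la K\Phi_1,\Phi_1\ra&=u(2+v-2u)+|q|^2,\\
\la K\Phi_2,\Phi_2\ra&=v(2+u-2v)+|q|^2 .
\end{align*}
A non-zero holomorphic section $\psi$ of a Hermitian bundle satisfies
$\Delta\log|\psi|^2\ge-\la K\psi,\psi\ra/|\psi|^2$ as distributions. Take
$\psi=(\Phi_1,\sqrt\eps\,\Phi_2)$ with $0<\eps<1$. Then
\begin{align*}
\Delta\log(u+\eps v)&\ge 2u-v-2+\frac{3\eps v(v-u)-(1+\eps)|q|^2}{u+\eps v}\\
&\ge 2u-v-2-3\eps v-\frac2\eps\,\frac{|q|^2}{u+v}.
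\end{align*}
By \eqref{eq:EA}, $2\int_X|q|^2/(u+v)\le E(f)-\Area(f)$. Since
$4u-2v=(u+v)+3(u-v)$, integration gives
$$
E(f)+\frac{3\pi}2\tau\le4\pi(g-1)+6\eps E(f)+\frac2\eps\big(E(f)-\Area(f)\big).
$$
Let $n\to\infty$ and then $\eps\to0$. Exchanging $\Phi_1$ and $\Phi_2$
gives the same bound with $-\tau$ in place of $\tau$.
\end{proof}

Now let $\Gamma\subset\PUpo$ be discrete, and fix $o\in\CH$ and
$a>\delta(\Gamma)$. The functions $D_\gamma(y)=\log\cosh\dist(y,\gamma o)$
have uniformly bounded derivatives of each positive order, and
$|dD_\gamma|\le1$. Hence the probability measures
$$
\mu_y(\gamma)=e^{-aD_\gamma(y)}\Big/\sum_{\gamma'}e^{-aD_{\gamma'}(y)}
$$
define a smooth equivariant map $\CH\to\ell^1(\Gamma)$. For a real tangent
$2$-plane $P$ at $y$, put
$$
m_a(P)=\sum_\gamma\mu_y(\gamma)\,\big|dD_\gamma|_P\big|^2\le1 .
$$

\begin{prop}\label{prop:lower}
Let $\rho:\pi_1(X)\to\Gamma$ and $\alpha=\rho_*[X]$. Every smooth
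equivariant map $f$ satisfies
\begin{equation}\label{eq:lower}
\pi\|\alpha\|\le a^2\int_X m_a\,dA_f ,
\end{equation}
where $dA_f$ is the area element of $f$ and $m_a$ is evaluated on its
tangent planes. In particular, $\pi\|\alpha\|\le\delta(\Gamma)^2A(\rho)$.
\end{prop}
\begin{proof}
Let $c$ be as in Theorem~\ref{thm:gromov}(1). On the affine space
$\{\mu\in\ell^1(\Gamma):\sum\mu=1\}$, consider the constant $2$-form
$$
\Theta=\sum_{\gamma_1,\gamma_2}c(\gamma_0,\gamma_1,\gamma_2)\,
d\mu(\gamma_1)\wedge d\mu(\gamma_2).
$$
By the cocycle identity and $\sum d\mu=0$, it is independent of $\gamma_0$,
hence invariant. Its integral over the triangle spanned by three Dirac
masses is the corresponding value of $c$. The map $\mu\circ f$ is
equivariantly homotopic, along straight lines, to a simplicial map taking
vertices to Dirac masses. Therefore
$\int_X(\mu\circ f)^*\Theta=\la c,\alpha\ra$. It remains to show that the
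value $\Theta_P$ of $\mu^*\Theta$ on an orthonormal basis of $P$ satisfies
$|\Theta_P|\le a^2m_a(P)/\pi$.

Let $W(\gamma)\in\R^2$ be $d\log\mu_y(\gamma)$ evaluated on this basis. It
is $-a\,dD_\gamma|_P$ minus its mean, so
$$
\sum\mu_yW=0,\qquad L:=\sum\mu_y|W|\le a\sqrt{m_a(P)} .
$$
We may assume $L>0$. Let $\gamma_0,\gamma_1,\gamma_2$ be independent with
law $\mu_y|W|/L$, and put $n_i=W(\gamma_i)/|W(\gamma_i)|$. These unit
vectors have mean zero. Averaging over $\gamma_0$ and then over cyclic
permutations,
$$
\Theta_P=L^2\,\mathbb E\big[c(\gamma_0,\gamma_1,\gamma_2)\det(n_1,n_2)\big]
=\frac{L^2}3\,\mathbb E\big[c(\gamma_0,\gamma_1,\gamma_2)\,T\big],
$$
where $T=\det(n_0,n_1)+\det(n_1,n_2)+\det(n_2,n_0)$. This is twice the
signed area of the triangle $n_0n_1n_2$, so its sign is the orientation
cocycle $\mathrm{or}(n_0,n_1,n_2)$ of the circle. Hence
$$
|\Theta_P|\le\frac{L^2}3\,\mathbb E|T|
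=L^2\,\mathbb E\big[\mathrm{or}(n_0,n_1,n_2)\det(n_1,n_2)\big].
$$
By the cocycle identity again, $n_0$ may be replaced by a fixed direction,
different from those of all the $W(\gamma)$. Order the vectors
$w_\gamma=\mu_y(\gamma)W(\gamma)$ by their angle from this direction. The
right side becomes $2\sum_{\gamma<\gamma'}\det(w_\gamma,w_{\gamma'})$. This
is four times the area enclosed by the closed convex curve obtained by
laying the $w_\gamma$ end to end in that order. The curve has length $L$,
so the isoperimetric inequality gives $|\Theta_P|\le L^2/\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\alpha=\rho_*[X]$ and $\delta=\delta(\Gamma)$, and suppose first that
$\tau\ne0$. Let $\rho':\pi_1(X')\to\Gamma$ represent $n\alpha$. The form
$\omega$ defines a class in $H^2(\Gamma;\R)$, so $\tau(\rho')=n\tau\ne0$.
Thus $\rho'$ has no fixed point at infinity, and the two propositions give
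$$
\pi n\|\alpha\|\le\delta^2A(\rho'),\qquad
0\le A(\rho')\le\pi(4g'-4)-\tfrac{3\pi}2n|\tau| .
$$
By Theorem~\ref{thm:gromov}(2), it follows that
$\|\alpha\|\ge\frac32|\tau|>0$ and
$$
\|\alpha\|\le\delta^2\big(\|\alpha\|-\tfrac32|\tau|\big).
$$
Since $\|\alpha\|\le4g-4$, we obtain $\delta^{-2}\le1-3s/4$.

If $\rho$ is faithful, we may replace $\Gamma$ by the image. This group is
discrete and not amenable, so it fixes no point at infinity. As
$\|\alpha\|=4g-4$, the two propositions give directly
\begin{equation}\label{eq:chain}
4\pi(g-1)\le\delta^2A(\rho)\le4\pi(g-1)\,\delta^2(1-3s/4).
\end{equation}

Now let $\rho$ be convex cocompact, with limit set $\Lambda$. If it
preserves a real plane or a complex line, then $(s,\delta)$ is $(0,1)$ or
$(1,2)$, and equality holds.

Conversely, suppose equality holds, and hence holds throughout
\eqref{eq:chain}. The energy of the harmonic map is a proper function on
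Teichm\"uller space \cite{GW}, so some $f$ has $\Area(f)=A(\rho)$. As $a$
decreases to $\delta$ along a suitable sequence, the measures $\mu_y$,
placed on the orbit of $o$, converge to normalized Patterson--Sullivan
measures. These have support $\Lambda$ \cite{Co2}. By \eqref{eq:lower} and
dominated convergence, $m_a(P)\to1$ for some tangent plane $P$ of $f$, at a
point $y$ say. So every ray from $y$ to $\Lambda$ is tangent to $P$.

In the ball model centered at $y$, the topological circle $\Lambda$ is
therefore the unit circle $n(\theta)$ of $P$. For some constant $\kappa$,
$$
\la n(\theta),n(\theta')\ra=\cos(\theta-\theta')+i\kappa\sin(\theta-\theta').
$$
If $\kappa=0$, then $\Lambda$ bounds a real hyperbolic plane. If
$\kappa\ne0$, then $1-\la n(\theta),n(\theta')\ra\sim-i\kappa(\theta-\theta')$,
so the Cartan invariant of a shrinking triple in $\Lambda$ tends to
$\pm\pi/2$. Any triple is shrunk to a point by the powers of some element
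of $\Gamma$. Hence all triples have Cartan invariant $\pm\pi/2$, and
$\Lambda$ bounds a complex line \cite[Chapter 7]{Go}.
\end{proof}

\section{The Extremal Hodge Bundles}

From now on $\tau=2d$ with $0<d<g-1$, so that $s=d/(g-1)$. Put
$$
t=2-s\in(1,2).
$$
An extremal Hodge bundle has $\deg V_2=t(g-1)$, $q=0$ and $K(V_2)=u$. So
$u$ has mean value $t$. By \eqref{eq:EA}, its harmonic map has area
$4\pi(g-1)-3\pi\tau/2$, the bound of Proposition~\ref{prop:upper}.

\begin{lemma}\label{lem:exist}
For each $p\ge2$, $\M_\tau$ contains an extremal Hodge bundle.
\end{lemma}
\begin{proof}
Choose $V_Q$ of degree $-d$ and an effective divisor $D$ of degree $3d$.
Put $V_2=V_Q\otimes\Omega$ and $V_1=V_Q\otimes\Omega^{-1}(D)$, with the
canonical maps $\Phi_1,\Phi_2$. The proper non-zero invariant sub-bundles
are $V_1$ and $V_Q\oplus V_1$, of degrees $2d-(2g-2)$ and $d-(2g-2)$. So
Theorem~\ref{thm:simpson} applies. For $p>2$, add a trivial bundle to
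$V_1$.
\end{proof}

Fix an extremal Hodge bundle, with holonomy $\rho$ and harmonic map $f$.

\begin{lemma}\label{lem:min}
The minimum $u_0$ of $u$ is greater than $1$.
\end{lemma}
\begin{proof}
Since $\Phi_1$ is a nowhere vanishing section of a line bundle,
\eqref{eq:hitchin} gives $\Delta\log u=2u-v-2$. Evaluating at a minimum
shows $u\ge1$. Then $\Delta\log u\le2(u-1)\le C\log u$. By the strong
maximum principle, either $u>1$ everywhere or $u\equiv1$. The second case
is excluded because $u$ has mean $t>1$.
\end{proof}

Over $\D$, identify the flat bundle with $\C^{p,1}$. As $\Phi^*$ vanishes
on $V_2$, holomorphic sections of $V_2$ are holomorphic maps to $\C^{p,1}$.
The metric of $V_2$ is $e^{\sigma_2}$ times a metric of constant curvature
$t$, for some function $\sigma_2$ on $X$. So $V_2$ is spanned by a
holomorphic map $\xi:\D\to\C^{p,1}$ with
\begin{equation}\label{eq:xi}
\la\xi,\xi\ra=(1-|z|^2)^te^{\sigma_2}.
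\end{equation}
The component of $\xi'$ orthogonal to $\xi$ is given by $\Phi_1$. Hence the
line $f(z)$ is spanned by
\begin{equation}\label{eq:eta}
\eta=\xi'-\big(\partial_z\log\la\xi,\xi\ra\big)\xi,\qquad
\la\eta,\eta\ra=-\frac{u\,\la\xi,\xi\ra}{(1-|z|^2)^2}.
\end{equation}
Let $o$ span $f(0)$, with $\la o,o\ra=-1$, and put
$$
\psi=\la\xi,o\ra,\qquad F=|\psi|\,\la\xi,\xi\ra^{-1/2},\qquad
\ell(z)=\dist(f(0),f(z)).
$$
The function $\psi$ is holomorphic and vanishes at $0$. Its zeros are
simple because $\la\eta,o\ra\ne0$. By \eqref{eq:eta}, and by decomposing
$o$ along $V_2\oplus V_Q\oplus V_1$,
\begin{equation}\label{eq:grad}
|\nabla F|=\sqrt u\,\cosh\ell\ \text{ where }F\neq0,\qquad
\cosh^2\ell\ge1+F^2 .
\end{equation}

\begin{prop}\label{prop:cc}
The only zero of $\psi$ is $0$, and $\ell(z)\ge\sqrt{u_0}\,r(0,z)$. Hence
$\rho$ is convex cocompact and $\delta(\rho)\le2/\sqrt{u_0}<2$.
\end{prop}
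\begin{proof}
Put $\vartheta=\operatorname{arcsinh}F$. By \eqref{eq:grad},
$\vartheta\le\ell$, and $|\nabla\vartheta|\ge\sqrt{u_0}$ away from the
zeros of $\psi$. So the descending gradient line from $z$ has length at
most $\vartheta(z)/\sqrt{u_0}$ and ends at a zero of $\psi$. The zeros are
isolated minima of $\vartheta$, so their basins are open. As $\D$ is
connected, there is only one basin. Thus
$\sqrt{u_0}\,r(0,z)\le\vartheta(z)\le\ell(z)$. Apply this to the points
$z=\gamma(0)$ for $\gamma\in\pi_1(X)$.
\end{proof}

\begin{prop}\label{prop:sharp}
$\delta(\rho)\ge2/t$.
\end{prop}
\begin{proof}
We first show that $R=\cosh\ell/F$ is bounded on $\{r(0,z)\ge2\}$. Let
$z_1$ lie in this set, and let $C_1$ be a Lipschitz constant for $f$. On
the ball of radius $1$ about $z_1$, the function
$$
G=\log\cosh\ell(z_1)+C_1-\log F
$$
is smooth and non-negative, and $\Delta G=-u/2$ is bounded. Harnack's
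inequality and the interior gradient estimate give
$|\nabla G(z_1)|\le C(1+G(z_1))$, with $C$ independent of $z_1$. By
\eqref{eq:grad}, this implies
$$
\sqrt{u_0}\,R(z_1)\le C\big(1+C_1+\log R(z_1)\big).
$$
So $R$ is bounded.

Since $X$ is compact, the Poincar\'e series of $\rho$ with exponent $a$
converges exactly when $(\cosh\ell)^{-a}$ is integrable on $\D$. Take
$a=2/t$. By \eqref{eq:xi} and the bound on $R$, this integral is at least a
positive multiple of
$$
\int_{r(0,z)\ge2}|\psi(z)|^{-a}\,\frac{dx\,dy}{1-|z|^2}.
$$
The function $\psi(z)/z$ has no zeros, so $|\psi(z)/z|^{-a}$ is
subharmonic. Its means over circles about $0$ are at least
$|\psi'(0)|^{-a}$. Hence the integral diverges.
\end{proof}

This proves Theorem~\ref{thm:hodge}(1).

\section{The Hodge Bundles of Large Rank}

To prove Theorem~\ref{thm:hodge}(2), we construct extremal Hodge bundles
for which the function $\sigma_2$ in \eqref{eq:xi} is uniformly small. Put
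$$
\nu=2-2s,\qquad\beta=2+s .
$$
Fix a line bundle $V_Q$ of degree $-d$ with a metric of constant curvature
$-s$. Let $V_2=V_Q\otimes\Omega$, let $\Phi_1$ be the identity, and scale
the product metric on $V_2$ so that $|\Phi_1|^2=t$. It remains to choose
$V_1$ and $\Phi_2$. In this section, $C$ denotes constants depending only
on $X$ and $d$.

\subsection{The bundle $V_1$}

\begin{prop}\label{prop:gap}
For each large prime $N$, there is a Hermitian holomorphic bundle $U_N$ of
rank $N$, degree $2d-(2g-2)$ and curvature $-(\nu/N)I$ with the following
properties.
\begin{enumerate}
\item For each $\gamma\ne1$ in $\pi_1(X)$, a unitary matrix $M_\gamma$
representing the projective holonomy of $\gamma$ has
$|\tr M_\gamma|\le\sqrt N$ once $N$ is large.
\item For each smooth section $T$ of $\End U_N$, there is $c\in\C$ with
$\int_X|T-cI|^2\le C\int_X|\bar\partial T|^2$.
\end{enumerate}
\end{prop}
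\begin{proof}
Let $a_i,b_i$ be standard generators of $\pi_1(X)$. By \cite[Section 6]{AB},
a bundle of the required rank, degree and curvature is given by matrices
$A_i,B_i\in\mathrm U(N)$ for which $\prod[A_i,B_i]$ is a prescribed scalar
$e^{2\pi im/N}$. Here $m=\pm(2g-2-2d)$, which is non-zero modulo large $N$.

By \cite{Ta}, there is a discrete faithful representation
$\pi_1(X)\to\SL_2(\Q)$. Fix one and reduce it modulo $N$. The subgroup
$\la a_1,b_1\ra$ is Zariski dense in $\SL_2$. Hence for large $N$ it maps
onto $\SL_2(\F_N)$ \cite{MVW}, and the resulting Cayley graphs have a
spectral gap independent of $N$ \cite{SV}.

Let $G_N$ be the semi-direct product of $\SL_2(\F_N)$ with the Heisenberg
group of $(\F_N^2,\det)$. It is a central extension of
$\F_N^2\rtimes\SL_2(\F_N)$ by $\F_N$. The Weil representation \cite{Ge} is
a unitary action of $G_N$ on $\C^N$ in which the central element $c$ acts
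by $e^{2\pi ic/N}$. The space $\End\C^N$ has an orthonormal basis
$\{W_x\}_{x\in\F_N^2}$, with $W_0$ scalar, on which $(w,A)$ acts by
conjugation as
\begin{equation}\label{eq:weil}
W_x\longmapsto e^{2\pi i\det(w,Ax)/N}\,W_{Ax}.
\end{equation}

A cocycle $w\in Z^1(\pi_1(X),\F_N^2)$ defines a homomorphism to
$\F_N^2\rtimes\SL_2(\F_N)$. When the generators are lifted to $G_N$, the
product of commutators is the central element
$\pm\frac12\la w\cup w,[X]\ra$. We claim that it can be made equal to $m$
with $w(a_1)=w(b_1)=0$.

Let $Y\subset X$ be the one-holed torus carrying $a_1,b_1$, and let $Y'$ be
the complementary subsurface. The element $[a_1,b_1]$ is hyperbolic, so $1$
is not an eigenvalue of it modulo large $N$. Thus $\partial Y'$ has no
cohomology with coefficients in $\F_N^2$, and
$$
H^1(X,Y)\cong H^1(Y',\partial Y')\cong H^1(Y').
$$
This space has dimension at least $-2\chi(Y')=4g-6\ge2$. By Lefschetz
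duality, the cup square is a non-degenerate quadratic form on it. Such a
form over $\F_N$ takes every non-zero value, and the claim follows. Let
$U_N$ be the resulting bundle.

The number $|\tr M_\gamma|^2$ is the trace of conjugation by $M_\gamma$. By
\eqref{eq:weil}, it is at most the number of vectors of $\F_N^2$ fixed by
$\gamma$. This proves (1).

For (2), let $T_0$ be a traceless matrix, regarded as a function on
$\F_N^2\setminus\{0\}$. Suppose each generator moves it by at most $\eps$.
The elements $a_1,b_1$ act by permutations, and $\SL_2(\F_N)$ is transitive
on this set. So the spectral gap puts $T_0$ within $C\eps$ of a constant
function $T_1$. Since $m\ne0$, some generator $\gamma$ has $w(\gamma)\ne0$.
It multiplies $T_1$ by a non-trivial character, so
$\la\gamma T_1,T_1\ra\le0$. Hence $|T_1|\le|\gamma T_1-T_1|\le C\eps$, and
$|T_0|\le C\eps$.

A traceless section $T$ of the flat unitary bundle $\End U_N$ is an
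equivariant matrix-valued function on $\D$. Take a ball containing a
fundamental domain and its translates by the generators. By the Poincar\'e
inequality on this ball, $T$ is within $C\|\nabla T\|_{L^2(X)}$ of its mean
$T_0$ in $L^2$. So the generators move $T_0$ by at most
$C\|\nabla T\|_{L^2}$, and therefore $\|T\|_{L^2}\le C\|\nabla T\|_{L^2}$.
The scalar part of a section is handled by the Poincar\'e inequality on
$X$. Finally, $\|\partial T\|_{L^2}=\|\bar\partial T\|_{L^2}$ by flatness.
\end{proof}

\subsection{The Higgs field}
Put $V_1=U_N$. The bundle $V_1\otimes V_Q^{-1}\otimes\Omega$ has constant
curvature $\beta_N=\beta-\nu/N$. Over $\D$, it is the trivial bundle $\C^N$
with its metric multiplied by $(1-|z|^2)^{\beta_N}$. Its holomorphic
sections over $X$ are the holomorphic maps $\phi:\D\to\C^N$ with
$$
\phi(z)=\gamma'(z)^{\beta_N/2}M_\gamma^{-1}\phi(\gamma z),
$$
for suitable choices of the branches and of the scalar factors in
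$M_\gamma$.

\begin{lemma}\label{lem:section}
There are sections $\phi_N$ such that
$\la\phi_N(z),\phi_N(w)\ra\to(1-z\bar w)^{-\beta}$ locally uniformly on
$\D\times\D$.
\end{lemma}
\begin{proof}
By unfolding, the reproducing kernel of the space of sections is a positive
multiple of the Poincar\'e series
$$
B_N(z,w)=\sum_\gamma\gamma'(z)^{\beta_N/2}\,
(1-\gamma(z)\bar w)^{-\beta_N}M_\gamma^{-1}.
$$
For large $N$ we have $\beta_N\ge2+s/2$. So the series converges in
operator norm, uniformly in $N$ and locally uniformly in $(z,w)$. By
Proposition~\ref{prop:gap}(1), $N^{-1}\tr B_N\to(1-z\bar w)^{-\beta}$.

Write $B_N(z,w)=\sum_i\varphi_i(z)\varphi_i(w)^*$ for a basis of sections
$\varphi_i$. Put $\phi=N^{-1/2}\sum\zeta_i\varphi_i$, where the $\zeta_i$
are independent standard complex Gaussians. Then $\la\phi(z),\phi(w)\ra$
has mean $N^{-1}\tr B_N(z,w)$ and variance
$$
N^{-2}\tr\big(B_N(z,z)B_N(w,w)\big)=O(1/N),
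$$
locally uniformly. Hence samples $\phi_N$ can be chosen for which the
kernels converge in $L^2_{\mathrm{loc}}$. They are holomorphic in
$(z,\bar w)$, so they converge locally uniformly with all derivatives.
\end{proof}

\begin{prop}\label{prop:approx}
Let $\eps>0$. For all large primes $N$, there are a Higgs field $\Phi_2$
and a metric on $V_1$, between $1$ and $C$ times that of $U_N$, such that
the resulting graded metric $k$ on $V=V_2\oplus V_Q\oplus V_1$ satisfies
$$
\sup_X|\E(k)|\le\eps,\qquad \sup_X\big||\Phi_2|_k^2-\nu\big|\le\eps .
$$
\end{prop}
\begin{proof}
Fix an integer $J\ge2$. Put $b_j=j(j+\beta-1)$, and define $c_0,\dots,c_J$
by
$$
c_J=1,\qquad
\frac{c_j}{c_{j-1}}=1-\frac{\nu}{b_j}\Big(1-\frac jJ\Big)\quad(1\le j\le J).
$$
Since $b_1=\beta>\nu$, we have $1\le c_j\le\prod_{i\ge1}(1-\nu/b_i)^{-1}$.
This bound is finite and independent of $J$.

Let $\phi=\phi_N$. The limit kernel in Lemma~\ref{lem:section} is that of
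the curve
$$
\phi_\infty(z)=\Big(\sqrt{\beta(\beta+1)\cdots(\beta+j-1)/j!}\;z^j\Big)_{j\ge0}
\in\ell^2 .
$$
So for large $N$, the vectors $\phi,\phi',\dots,\phi^{(J)}$ are independent
on a compact fundamental domain. The span $E_j$ of the first $j$ of them is
then a holomorphic sub-bundle of $U_N$ over $X$. Let $P_j$ be the
orthogonal projection onto $E_{j+1}\ominus E_j$. Give $V_1$ the metric
$\la H\,\cdot\,,\cdot\ra$, and define $\Phi_2$, by
$$
H=I+\sum_{j=0}^{J-1}(c_j-1)P_j,\qquad \Phi_2=\sqrt{\nu/c_0}\;\phi .
$$
Then $v=|\Phi_2|_k^2$ tends to $\nu$ uniformly as $N\to\infty$, and
$\Phi_2\Phi_2^*=vP_0$. On $V_2$, $V_Q$ and $V_1$, the blocks of $\E(k)$ are
$$
0,\qquad\nu-v,\qquad-\frac\nu NI+K(H)+vP_0 .
$$
Here $K(H)$ is computed in the trivialization over $\D$. The scalar term
has norm $\nu/\sqrt N$.

The matrix $H-I$ is a linear combination of the $\phi^{(i)}(\phi^{(j)})^*$
with $i,j<J$, and the coefficients are smooth functions of the Gram matrix
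of these vectors. Hence $|K(H)+vP_0|_k$ is a continuous function of $z$,
$v$ and the Gram matrix of $\phi,\dots,\phi^{(J)}$ at $z$. It therefore
converges uniformly on the fundamental domain to the same quantity for
$\phi_\infty$. The kernel $(1-z\bar w)^{-\beta}$ is M\"obius covariant, so
it suffices to compute this quantity at $z=0$.

There $K(H)$ is diagonal, by rotational symmetry. In the flat metric, the
second fundamental form $E_j/E_{j-1}\to(E_{j+1}/E_j)\otimes\Omega$ has
squared norm $b_j$. In the metric $H$, it has squared norm
$b_j'=b_jc_j/c_{j-1}$, where $c_j=1$ for $j\ge J$. The metric of
$E_{j+1}/E_j$ is multiplied by a constant, so its curvature does not
change. The curvature formulas for sub-bundles and quotients now give
$$
K(H)_{jj}=(b_j-b_j')-(b_{j+1}-b_{j+1}'),\qquad b_0=b_0'=0 .
$$
For $j\ge1$ we have $b_j-b_j'=\nu\max(1-j/J,0)$. Hence
$$
K(H)+\nu P_0=\frac\nu J\,(P_0+\dots+P_{J-1}),
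$$
which has norm $\nu/\sqrt J$. Choose $J$ large, and then $N$ large.
\end{proof}

\subsection{The harmonic metric}

\begin{prop}\label{prop:solve}
If $\eps$ is small, the Hodge bundle of Proposition~\ref{prop:approx} has a
graded harmonic metric $h=ke^\sigma$ with $\sup_X|\sigma|\le C\eps$.
\end{prop}
\begin{proof}
All norms are taken with respect to $k$. Put
$|D''T|^2=|\bar\partial T|^2+|[\Phi,T]|^2$. We claim that every graded
endomorphism $T=(T_2,T_Q,T_1)$ with $\int_X\tr T=0$ satisfies
\begin{equation}\label{eq:gap}
\int_X|T|^2\le C\int_X|D''T|^2 .
\end{equation}
The two metrics on $V_1$ are uniformly equivalent. So by
Proposition~\ref{prop:gap}(2), $T_1$ is within $C\|D''T\|_{L^2}$ of a
constant scalar $c$ in $L^2$. The components of $[\Phi,T]$ are
$(T_Q-T_1)\Phi_2$ and $(T_2-T_Q)\Phi_1$, and $|\Phi_1|,|\Phi_2|$ are
bounded below. Hence the same estimate holds for $T_Q-c$, and then for
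$T_2-c$. As $T$ is $L^2$-orthogonal to $I$, the claim follows.

Let $W$ be a proper non-zero graded invariant sub-bundle, and let $T$ be
the traceless part of the orthogonal projection onto $W$. Then $|T|^2$ is
constant and at least $1/2$. The Chern--Weil formula \cite[Lemma 3.2]{Si},
with $\deg V=0$, gives
$$
\pi\deg W=\int_X\big(\tr(T\,\E(k))-|D''T|^2\big)
\le\int_X\big(\eps|T|-C^{-1}|T|^2\big).
$$
This is negative for small $\eps$. By Theorem~\ref{thm:simpson}, there is a
graded harmonic metric $h=ke^\sigma$. Scale it so that $\int_X\tr\sigma=0$,
and put $M=\sup|\sigma|$.

We have
$$
\E(h)-\E(k)=-\bar\partial(e^{-\sigma}\partial_ke^\sigma)
+[\Phi,\,e^{-\sigma}\Phi^*e^\sigma-\Phi^*].
$$
Multiply by $\sigma$ and take the trace in an eigenbasis of $\sigma$, as in
\cite{Si}. The result is
$$
-\tr(\sigma\,\E(k))=-\tfrac12\Delta|\sigma|^2+Q .
$$
Here $Q$ is the sum of the squared moduli of the entries of
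$\bar\partial\sigma$ and $[\Phi,\sigma]$, each weighted by $(e^x-1)/x$ for
a difference $x$ of two eigenvalues of $\sigma$. Since
$(e^x-1)/x\ge1/(1+|x|)$,
$$
\tfrac12\Delta|\sigma|^2\ge\frac{|D''\sigma|^2}{1+2M}-\eps M .
$$
Integrating and using \eqref{eq:gap}, we obtain
$\int_X|\sigma|^2\le C\eps M(1+M)$. Also $\Delta|\sigma|^2\ge-2\eps M$, so
the Green's function of $X$ gives $M^2\le C\int_X|\sigma|^2+C\eps M$. Thus
$M\le C\eps(1+M)$, which proves the proposition.
\end{proof}

\subsection{The limit of the critical exponents}
Apply Proposition~\ref{prop:solve} along a sequence $\eps_n\to0$. This
gives extremal Hodge bundles with Toledo invariant $\tau$, holonomies
$\rho_n$ and harmonic maps $f_n$. The functions $u$ and $v$ are uniformly
bounded, so the $f_n$ are uniformly Lipschitz. The curves $\xi_n$ of
\eqref{eq:xi} satisfy $\la\xi_n,\xi_n\ra\to(1-|z|^2)^t$.

\begin{prop}\label{prop:limit}
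$\limsup_n\delta(\rho_n)\le2/t$.
\end{prop}
\begin{proof}
Unit vectors orthogonal to the negative lines $x$ and $y$, respectively,
have inner product at most $\cosh\dist(x,y)$ in modulus. So the kernels
$\la\xi_n(z),\xi_n(w)\ra$ are locally uniformly bounded. They are
holomorphic in $(z,\bar w)$, and such a function is determined by its
values on the diagonal. By Montel's theorem, they converge to
$(1-z\bar w)^t$ locally uniformly with all derivatives.

Formula \eqref{eq:eta} expresses $\cosh\dist(f_n(z),f_n(w))$ in terms of
these kernels. In the limit,
$$
\la\eta(0),\eta(w)\ra=-t\,\frac{1+(t-1)|w|^2}{1-|w|^2},\qquad
\la\eta(w),\eta(w)\ra=-t(1-|w|^2)^{t-2}.
$$
By the M\"obius covariance of the limit kernel, it follows that
$$
\cosh\dist(f_n(z),f_n(w))\longrightarrow
\big(1+(t-1)\tanh^2r\big)\cosh^tr,\qquad r=r(z,w).
$$
By equivariance, the convergence is uniform for bounded $r$. The limiting
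distance differs from $tr$ by at most $\log4$. So for each $R$ and all
large $n$,
$$
|\dist(f_n(z),f_n(w))-t\,r(z,w)|\le2\qquad\text{when }r(z,w)\le2R .
$$

Let $y_0,y_1,\dots$ be the images under $f_n$ of points spaced $R$ apart on
a geodesic of $\D$. Consecutive ones are at least $tR-2$ apart, and the
Gromov products $(y_{i-1}|y_{i+1})_{y_i}$ are at most $3$. The spaces $\CH$
are $\mathrm{CAT}(-1)$, so they satisfy the four-point hyperbolicity
condition with a common constant $h_0$. For large $R$, induction on $i$
gives $(y_0|y_{i+1})_{y_i}\le3+h_0$. Hence
$$
\dist(y_0,y_i)\ge i\,(tR-8-2h_0).
$$
Therefore $\delta(\rho_n)\le2/\big(t-(8+2h_0)/R\big)$ for large $n$. Let
$R\to\infty$.
\end{proof}

Adding a trivial bundle to $V_1$ changes neither $\tau$ nor $\delta$. Since
$2/t=(1-s/2)^{-1}$, Proposition~\ref{prop:limit} proves
Theorem~\ref{thm:hodge}(2). In Corollary~\ref{cor:main}, the lower bound is
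Theorem~\ref{thm:main}. The upper bound is Theorem~\ref{thm:hodge}(2) when
$0<s<1$, and it is attained by Fuchsian representations when $s=0$ or
$s=1$. The square of the ratio of the two bounds is $(1-3s/4)/(1-s/2)^2$,
whose maximum is $9/8$, at $s=2/3$.

\end{document}
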